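# Projective weight modules over admissible affine vertex algebras in all ranks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arakawa, Creutzig and Kawasetsu conjectured that the weight category of an admissible affine vertex algebra $L_k(\mathfrak g)$ has finite-length projective covers, and that its principal block is equivalent to that of a small quantum group. They proved this for $\mathfrak{sl}_2$. We decide both statements for every simple $\mathfrak g$. The first always holds. At non-integral principal admissible levels, the second holds only for $\mathfrak{sl}_2$ and for $\mathfrak{sl}_3$ with denominator $2$. In all cases we present the principal block by a quiver with quadratic relations, read off from an affine hyperplane arrangement.

## 1. Introduction

Let $\mathfrak g$ be a simple Lie algebra of rank $r$ with Cartan subalgebra $\mathfrak h$. Let $k=-h^\vee+u/v$, with $\gcd(u,v)=1$, be an admissible level, and put $V=L_k(\mathfrak g)$. The level is *principal* if $v$ is coprime to the lacing number.

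As in [ACK], let $\mathcal C$ be the category of finitely generated $V$-modules on which $\mathfrak h$ acts semisimply and $L_0$ locally finitely, with finite-dimensional joint generalized eigenspaces. The *principal block* is the block of $V$. For $v=1$ the category is semisimple, so **we assume $v\ge2$**.

**Conjecture** [ACK, Conjecture 1.1]. Let $k$ be principal admissible.

1. Every simple object of $\mathcal C$ has a projective cover of finite length.
2. The principal block is equivalent to that of the (unrolled) small quantum group of the Langlands dual of $\mathfrak g$ at $e^{\pi i(k+h^\vee)}$.

### Previous results

For $\mathfrak{sl}_2$, [ACK] proves the conjecture and determines all blocks. That category has since been shown to be a ribbon tensor category [Cr, CMY]. Creutzig and Lentner [CL] identified it, as a braided category, in terms of quantum $\mathfrak{sl}_{2|1}$.

In higher rank the following is known.

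- The $V$-modules in category $\mathcal O$ are semisimple [A].
- Simple weight modules are classified in [FT, KR].
- Extensions between almost simple relaxed highest weight modules are reduced to their top spaces in [ACK].
- For $\mathfrak{sl}_3$, logarithmic modules are constructed in [ACG], and the projective covers at $k=-3/2$ are conjectured in [CRR].

To my knowledge, neither part of the conjecture had been decided for any $\mathfrak g$ of rank at least two.

### New results

**Theorem A.** *For every $\mathfrak g$ and every admissible $k$, principal or not, all objects of $\mathcal C$ have finite length. Every simple object has a projective cover and an injective hull in $\mathcal C$. The Jordan blocks of $L_0$ have size at most $r+1$.*

Let $L(\lambda)$ be a simple highest weight $V$-module. View a real affine root $\beta=\alpha+n\delta$ as the affine function $\alpha+n$ on $\mathfrak h_{\mathbb R}$. Let $\mathcal H$ be the set of zero hyperplanes of the real roots with $\langle\lambda,\beta^\vee\rangle\notin\mathbb Z$. For $H\in\mathcal H$, let $\beta_H=\alpha_H+n_H\delta$ be the positive root vanishing on $H$. The components of the complement of $\mathcal H$ are called *regions*.

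Form the quiver whose vertices are the regions, with one arrow from each region through each of its walls. Let $x_H$ be the formal sum of all arrows crossing $H$. Thus $x_H1_A=0$ if $H$ is not a wall of $A$. Let $R$ be the path algebra modulo the following relations, imposed at every vertex:
$$x_Hx_{H'}=x_{H'}x_H,\qquad\qquad \sum_{H\in\mathcal H}\alpha_H(h)\,x_H^2=0\quad(h\in\mathfrak h).\tag{1}$$
The signs of the $\alpha_H$ are immaterial, since negating the arrows that cross $H$ in one direction negates $x_H^2$.

**Theorem B.** *For every $\mathfrak g$ and every admissible $k$, the block of $L(\lambda)$ in $\mathcal C$ is equivalent to the category of finite-dimensional $R$-modules. Each $R1_A$ is finite-dimensional, of Loewy length at most $2r+1$. The nilpotent part of $L_0$ corresponds to $\sum_Hn_Hx_H^2$.*

For $\mathfrak{sl}_2$, $R$ is the infinite zigzag algebra, which gives the atypical blocks of [ACK].

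**Theorem C.** *Let $k$ be principal admissible with $v\ge2$. Part 2 of the conjecture holds if and only if $\mathfrak g=\mathfrak{sl}_2$, or $\mathfrak g=\mathfrak{sl}_3$ and $v=2$. In all other cases the principal block contains a projective object that is not injective.*

All equivalences are of abelian categories. Theorem A covers every block, while Theorem B covers the blocks containing a highest weight module.

**Sources of ideas.** We use Mathieu's twisted localization [Ma] and Arkhipov's twisting functors. Lemma 2.3 rests on the rank one case of Kostant's theorem on tensor products [Ko]. Lemma 2.5 follows [Fe, FT]. Non-semisimple Cartan actions appear as a tool in the appendix of [ACK]. Algebras similar to $R$ occur in hypertoric geometry [BLPW, MW].

## 2. Preliminaries

### 2.1 Conventions and quoted results

Let $\hat{\mathfrak g}=\mathfrak g[t^{\pm1}]\oplus\mathbb CK\oplus\mathbb Cd$, with Cartan subalgebra $\hat{\mathfrak h}$, and let $U=U(\hat{\mathfrak g})$. Long roots have squared length $2$. We regard weak $V$-modules as smooth $\hat{\mathfrak g}$-modules with $d=-L_0$. "Weight space" means generalized $\hat{\mathfrak h}$-weight space.

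Define $\widetilde{\mathcal C}\supset\mathcal C$ by requiring only that $\mathfrak h$ act locally finitely. For $h\in\hat{\mathfrak h}$, the nilpotent part $h^{\rm nil}$ is a module endomorphism. Objects of $\widetilde{\mathcal C}$ have finite-dimensional endomorphism algebras. They are therefore finite sums of indecomposables with local endomorphism algebras.

The weights $\mu$ of an indecomposable lie in one coset of the affine root lattice. Given this coset, call a real root $\beta$ *integral* if $\langle\mu,\beta^\vee\rangle\in\mathbb Z$. The non-integral roots define $\mathcal H$ and its regions as above. Since $k\notin\mathbb Z$,
$$\text{for long }\alpha,\text{ the roots }\alpha+n\delta\text{ and }\alpha+(n+1)\delta\text{ are never both integral.}\tag{2}$$
In particular, regions are bounded polytopes.

*Alcoves* are the chambers of the arrangement of all real roots. An alcove $a$ determines a subalgebra $\mathfrak n_a$, spanned by the root spaces that are positive on $a$, and a Weyl vector $\rho_a$. If $a'$ is adjacent to $a$ across $\beta=0$, with $\beta>0$ on $a$, then $\rho_{a'}=\rho_a-\beta$. "Highest weight" will mean highest weight for some alcove.

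We use three known facts.

**(F1)** For each alcove $a$ there are finitely many simple $a$-highest weight $V$-modules. Their highest weights satisfy $\langle\lambda+\rho_a,\beta^\vee\rangle\notin\mathbb Z_{\le0}$ for all real roots $\beta$ positive on $a$.

**(F2)** Every extension in $\widetilde{\mathcal C}$ between two simple $a$-highest weight modules splits.

Twisting by the affine Weyl group preserves $V$-modules, so one may take $a$ to be the fundamental alcove. Then (F1), and (F2) inside category $\mathcal O$, follow from the main theorem of [A]. Any extension as in (F2) does lie in $\mathcal O$. If its factors are distinct, it has no non-zero nilpotent endomorphism. If they are isomorphic, it is generated by its top space, which is semisimple by [AvE, Corollary 3.2].

**(F3)** [Ma] Consider a simple weight module with finite-dimensional weight spaces over a finite-dimensional reductive Lie algebra, on which all root vectors act injectively. Then some twist of it by complex powers of commuting root vectors, as in (3) below, contains a highest weight vector.

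### 2.2 Localization

Fix a real root $\beta$ and an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e$ of weight $\beta$. The vectors of a module $M$ killed by a power of $e$ form a submodule $M^+$. Those killed by a power of $f$ form a submodule $M^-$.

The Ore localization $D_\beta M=U[f^{-1}]\otimes_UM$ is exact in $M$. If $f$ is injective on $M$, put $\mathbb T_\beta M=D_\beta M/M$. If $f$ is bijective on $M$, the twist $\Psi^\beta_zM$ is the space $M$ with $g\in\hat{\mathfrak g}$ acting by
$$f^{-z}gf^{z}:=\sum_{j=0}^3\binom{-z}{j}(\operatorname{ad}f)^j(g)\,f^{-j}.\tag{3}$$
Here $z$ is a scalar, or a variable acting on $M\otimes\mathbb C[z]$ or on a truncation of it. The twist fixes $f$ and the Casimir element
$$\Omega=(h+1)^2+4fe=(h-1)^2+4ef.$$
It sends $h'\in\hat{\mathfrak h}$ to $h'-z\beta(h')$. Localizations and twists for commuting root vectors commute.

**Lemma 2.1.** *$D_\beta$ and $\Psi_z^\beta$ take $V$-modules to $V$-modules.*

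*Proof.* Smoothness follows from the finiteness of the sum (3). Let $\mathcal J$ be the span of the modes of the maximal ideal of $V^k(\mathfrak g)$.

By the commutator formula, $\operatorname{ad}f$ preserves $\mathcal J$. It acts locally nilpotently there. Indeed, the non-negative modes of a root vector shift the $\mathfrak h$-weight of a vector of $V^k(\mathfrak g)$ without raising its conformal weight. So for $\phi\in\mathcal J$ and $n\ge 0$ we have $f^j\phi\in\mathcal Jf^n\mathbb C[f]$ for large $j$. Hence $\mathcal J$ kills $D_\beta M$. So does the endomorphism $d+L_0$.

In the twisted action, the value of $\phi$ or of $d+L_0$ on a fixed vector is polynomial in $z$. It vanishes for integral $z$, hence identically. ∎

**Lemma 2.2.** *Let $X=X^+$ be a $U$-module on which $h$ is locally finite with non-integral eigenvalues, and let $X^e=\ker e$. Then $f$ is injective and $X=\bigoplus_{n\ge0}f^nX^e$. The map $Y\mapsto\mathbb T_\beta Y$ is an isomorphism between the submodule lattices of $X$ and $\mathbb T_\beta X$.*

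*Proof.* The first claim is the usual consequence of $ef^nw=nf^{n-1}(h-n+1)w$ for $w\in X^e$. By the same claim with $e$ and $f$ exchanged, a submodule of $\mathbb T_\beta X$ is generated over $\mathbb C[e]$ by its $f$-kernel. Its preimage in $D_\beta X$ is therefore
$$Z=X\oplus\bigoplus_{n<0}f^nY_0$$
for some $Y_0\subset X^e$. The space $Z'=\bigcap_{n\ge0}f^nZ=\bigoplus_{n\in\mathbb Z}f^nY_0$ is a submodule, because $\hat{\mathfrak g}f^n\subset f^{n-3}U$. Then $Y=X\cap Z'$ is the unique submodule with $\mathbb T_\beta Y=Z/X$. ∎

### 2.3 Central operators

On a module with finite-dimensional weight spaces, define
$$\tau_\beta=\exp(\pi ih)\bigl(\cos\pi\sqrt\Omega+\cos\pi h\bigr).$$
This is an entire function of the commuting, locally finite operators $h$ and $\Omega$.

**Lemma 2.3.** *$\tau_\beta$ is a natural $\hat{\mathfrak g}$-module endomorphism. It kills $\ker e$ and $\ker f$. It is invertible if $e$ and $f$ are both injective.*

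*Proof.* On $\mathbb C^2\otimes M$, the operator $s=\begin{pmatrix}1+h&2f\\2e&1-h\end{pmatrix}$ satisfies $s^2=1\otimes\Omega$, and the diagonal Casimir equals $(s+1)^2$. So the diagonal action of $\cos\pi\sqrt\Omega$ is $-1\otimes\cos\pi\sqrt\Omega$.

Put $c=\exp(\pi ih)\cos\pi\sqrt\Omega$. It acts diagonally as $1\otimes c$ on $\mathbb C^2\otimes M$. By taking summands of tensor powers, the same holds on $E\otimes M$ for every finite-dimensional $\mathfrak{sl}_2$-module $E$. Now $\hat{\mathfrak g}$ is a sum of such modules $E$, and the action maps $E\otimes M\to M$ are $\mathfrak{sl}_2$-linear. Hence $c$ commutes with $\hat{\mathfrak g}$. So does $\exp(2\pi ih)$, and therefore so does $\tau_\beta$.

On $\ker e$ and $\ker f$ we have $\Omega=(h\pm1)^2$, so $\tau_\beta=0$ there. If $\tau_\beta$ is not invertible, some joint eigenvalue of $(h,\Omega)$ has the form $(m,\sigma^2)$ with $\sigma\in m+1+2\mathbb Z$. If $e$ and $f$ were injective, we could move an eigenvector to $h$-weight $\sigma-1$, where $fe$ kills it. This is a contradiction. ∎

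Suppose now that $\beta$ is non-integral and $\tau_\beta$ is nilpotent on $M$. Each joint eigenvalue of $(h,\Omega)$ is then $(m,\sigma^2)$ for a unique $\sigma\in m+1+2\mathbb Z$, and $\sigma\neq0$. Using this branch of the square root, set
$$N=\tfrac12(\sqrt\Omega-h-1),\qquad\text{so that}\qquad fe=(N+h+1)N,\quad [N,f]=f,\quad[N,e]=-e.$$
The eigenvalues of $N$ are integers. Let $\theta_\beta$ be its nilpotent part. Note that $\theta_{-\beta}=-\theta_\beta$.

**Lemma 2.4.** *$\theta_\beta$ is a natural $\hat{\mathfrak g}$-module endomorphism, and it kills $M^+$ and $M^-$. If $f$ is injective, then $\ker\theta_\beta=M\cap D_\beta(M^+)$.*

*Proof.* Put $\kappa=\exp(2\pi ih)$ and $\zeta=\exp(2\pi i\theta_\beta)$. Then $2\tau_\beta=(1-\zeta)(\kappa-\zeta^{-1})$. As a series in $\theta_\beta$, this has no constant term and has the invertible linear coefficient $-2\pi i(\kappa-1)$. So $\theta_\beta$ is a series in $\tau_\beta$ with coefficients in $\mathbb C[\kappa,(\kappa-1)^{-1}]$, and it commutes with $\hat{\mathfrak g}$.

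On $f^n\ker e$ we have $N=n$, so $\theta_\beta$ kills $M^+$. By symmetry it kills $M^-$. If $f$ is injective, it also kills $M\cap D_\beta(M^+)$.

Conversely, $\ker\theta_\beta$ is spanned by eigenvectors of $N$. Multiplying such a vector by a power of $f$, we obtain $w$ with $Nw=nw$ and $n\ge0$. Then $fe\cdot e^nw=0$, so $w\in M^+$. ∎

### 2.4 Simple modules

For $p\in\mathfrak h_{\mathbb R}$, let $\mathfrak l_p$ and $\mathfrak u_p$ be the zero and positive parts of $\hat{\mathfrak g}$ under $\operatorname{ad}(d+p)$. The algebra $\mathfrak l_p$ is finite-dimensional and reductive.

**Lemma 2.5.** *Let $L\in\widetilde{\mathcal C}$ be simple. There is a point $p$ such that the root vectors of $\mathfrak l_p$ are injective on $L$, and $\mathfrak u_p$ kills a non-zero weight vector of $L$.*

*Proof.* The action of $\hat{\mathfrak h}$ is semisimple. Each real root vector is injective or locally nilpotent; in the first case call the root injective.

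Let $\mu$ be a weight and let $\beta$ be non-injective. Then only finitely many $\mu+n\beta$ with $n>0$ are weights. Otherwise there would be non-zero $w_n\in L_{\mu+n\beta}\cap\ker e$ for infinitely many $n$. For large $n$ the vectors $f^nw_n\in L_\mu$ would be non-zero, with distinct $\Omega$-eigenvalues.

Let $\Gamma$ be the rational cone spanned by the injective roots. By the previous paragraph, every real root in $\Gamma$ is injective. For each long $\alpha$, the root $\alpha-n\delta$ is injective for infinitely many $n>0$, by smoothness, (2) and Lemma 2.2. So $-\delta\in\Gamma$. Smoothness also shows that $\delta\notin\Gamma$, and that $\Gamma$ is generated by $-\delta$ and finitely many roots.

By Farkas' lemma, $\Pi=\{p:\gamma(p)\le0\text{ for all }\gamma\in\Gamma\}$ is non-empty, and a real root lies in $\Gamma$ exactly when it is non-positive on $\Pi$. Choose $p$ generic in $\Pi$. Then the real roots vanishing at $p$ are injective, and those positive at $p$ are not.

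The algebra $t\mathfrak h[t]$ also acts locally nilpotently. Otherwise, for some $w\in L_\mu$, the space $U(t\mathfrak h[t])w$ contains non-zero vectors $w_n$ of weight $\mu+n\delta$ for infinitely many $n$. Take $b\in\mathfrak h$ with $(b,b)=1$. For large $m,n$ we have $b_mb_{-n}w_n=\delta_{mn}nk\,w_n$. So infinitely many of the vectors $b_{-n}w_n\in L_\mu$ are independent, which is impossible.

By smoothness and the PBW theorem, $U(\mathfrak u_p)w$ is now finite-dimensional. It therefore contains the required vector. ∎

It follows that $\operatorname{Re}\mu(d+p)$ is bounded above on the weights of $L$, and that the top $(d+p)$-eigenspace $L^{\rm top}$ is a simple $\mathfrak l_p$-module. By Lemma 2.3, $L$ is a highest weight module exactly when all $\tau_\beta$ vanish on it.

## 3. Finite length and blocks

**Lemma 3.1.** *Let $L$ be a simple $a$-highest weight $V$-module of highest weight $\lambda$. Let $a'$ be adjacent to $a$ across $\beta=0$, with $\beta>0$ on $a$.*

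1. *If $\beta$ is integral, then $L$ is $a'$-highest weight, with highest weight $\lambda'$ given by $\lambda'+\rho_{a'}=s_\beta(\lambda+\rho_a)$.*
2. *Otherwise $\mathbb T_\beta L$ is a simple $a'$-highest weight $V$-module, with $\lambda'+\rho_{a'}=\lambda+\rho_a$.*

*Proof.* Let $w$ be the highest weight vector. The subalgebra $\mathfrak n_a\cap\mathfrak n_{a'}$ is stable under $\operatorname{ad}f$, so it kills every $f^nw$. In case 1, $n=\langle\lambda,\beta^\vee\rangle$ is non-negative by (F1), and $f^nw$ is the new highest weight vector. In case 2, $\mathbb T_\beta L$ is a simple $V$-module by Lemmas 2.1 and 2.2, and the new vector is the class of $f^{-1}w$. ∎

So a simple highest weight module is highest weight for all alcoves in one region. This region is unique, because a non-integral root vector is locally nilpotent exactly when its root is positive on the region.

**Proposition 3.2.** *Every $M\in\widetilde{\mathcal C}$ has finite length.*

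*Proof.* We may assume that $M$ is indecomposable.

Suppose first that all $\tau_\beta$ are nilpotent on $M$. Then all simple subquotients are highest weight. By smoothness and (2), for every long $\alpha$ there is a non-integral root $\alpha+n\delta$ whose root vector kills a finite generating set of $M$. This root vector is locally nilpotent on $M$. So the regions of all simple subquotients lie in one bounded set. By (F1), only finitely many simple modules occur. Since weight spaces are finite-dimensional, $M$ has finite length.

In general, take a simple subquotient $L$ and a point $p$ as in Lemma 2.5. Apply (F3) to $L^{\rm top}$. This gives commuting root vectors $f_i\in\mathfrak l_p$ and a twist $\Psi$; let $D$ denote localization at the $f_i$.

For roots $\beta$ of $\mathfrak l_p$, the operator $\tau_\beta$ is invertible on $L$, hence on $M$. So the $f_i$ are bijective on every subquotient of $M$. The module $\Psi L$ contains a highest weight vector, which every $\tau_\beta$ kills. Since $\operatorname{End}\Psi M=\operatorname{End}M$ is local, every $\tau_\beta$ is nilpotent on $\Psi M$.

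Let $M^\flat\subset\Psi M$ be the submodule generated by a finite generating set of $M$. Then $DM^\flat=\Psi M$. Hence $\Psi Y=D(\Psi Y\cap M^\flat)$ for every submodule $Y\subset M$. By the first case,
$$\operatorname{length}M\le\operatorname{length}M^\flat<\infty.\tag{4}$$
∎

By Lemma 2.5 and Proposition 3.2, the conformal weights of $M$ are bounded below in each $\mathfrak h$-weight. So the contragredient of $M$ is a $V$-module [HLZ, §2]. Twisting it by the Chevalley involution gives an exact duality $M\mapsto M^\vee$ on $\widetilde{\mathcal C}$ and on $\mathcal C$. This duality fixes the simple highest weight modules and transposes $\hat{\mathfrak h}$, $\Omega$ and $\theta_\beta$.

Now fix a simple highest weight $V$-module, with alcove $a_0$, highest weight $\lambda$ and region $A_0$. Take each $\beta_H$ positive on $a_0$.

The group generated by the integral reflections acts simply transitively on the chambers of the integral hyperplanes. For an alcove $a$, let $w_a$ be the element taking the chamber of $a_0$ to that of $a$. Consider the simple $a$-highest weight module of highest weight $w_a(\lambda+\rho_{a_0})-\rho_a$. By Lemma 3.1 it is a $V$-module, and it depends only on the region $A\supset a$. Call it $L_A$.

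Let $S(A,B)\subset\mathcal H$ be the set of hyperplanes separating $A$ from $B$. Write $B=A^S$ if $S(A,B)=S$. If $H$ is a wall of $A$ and $\beta=\pm\beta_H$ is positive on $A$, Lemma 3.1 gives a non-split sequence
$$0\to L_A\to D_\beta L_A\to L_{A^H}\to0.\tag{5}$$

**Proposition 3.3.** *Let $L'$ be a simple highest weight $V$-module with weights in the same coset, and let $B$ be its region. The Yoneda product with the classes (5) along any shortest path from $A$ to $B$ gives an isomorphism*
$$\operatorname{Ext}_U^{\,j-|S(A,B)|}(L',L_B)\cong\operatorname{Ext}_U^{\,j}(L',L_A).$$

*Proof.* Let $H\in S(A,B)$ be a wall of $A$, with $\beta$ as in (5). Then $D_\beta L'=0$. By flatness of localization, $\operatorname{Ext}^\bullet_U(L',D_\beta L_A)=0$. So the connecting maps of (5) are bijective, and we conclude by induction. ∎

Let $\widetilde{\mathcal B}\subset\widetilde{\mathcal C}$ and $\mathcal B\subset\mathcal C$ consist of the modules whose composition factors are among the $L_A$.

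**These are blocks.** Suppose a simple module $L'$ has a non-split extension with $L_A$. By duality we may assume that $L_A$ is the submodule. All $\tau_\beta$ vanish on $L'$, so $L'$ is highest weight, with some region $B$. By (F2), $B\ne A$. Proposition 3.3 then forces $|S(A,B)|=1$ and $L'\cong L_B$. Finally, the sequences (5) link all the $L_A$.

## 4. Injective hulls with non-semisimple Cartan action

We work in the category of unions of objects of $\widetilde{\mathcal B}$. It is a locally finite Grothendieck category. So it has injective hulls, and every exact contravariant linear functor from $\widetilde{\mathcal B}$ to vector spaces is represented by an injective object [Ga, Ch. II]. Let $I_A$ be the injective hull of $L_A$.

Put $\theta_H=\theta_{\beta_H}$ and $\theta_T=\prod_{H\in T}\theta_H$. Let $\mathbb S$ be the local ring of formal power series in the $\theta_H$ that involve only finitely many variables. It acts naturally on all objects.

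**Lemma 4.1.** *Let $H\in\mathcal H$, and let $\beta=\pm\beta_H$ be positive on $A$.*

1. *If $H$ is not a wall of $A$, then $I_A=I_A^+$ and $\theta_HI_A=0$.*
2. *If $H$ is a wall, there are maps $x:I_A\to I_{A^H}$ and $y:I_{A^H}\to I_A$, with kernels $I_A^+$ and $I_{A^H}^-$, such that $yx=\theta_H$.*
3. *If $H\in S(A,B)$, every map $I_A\to I_B$ is zero in case 1 and factors through $x$ in case 2.*

*Proof.* The element $f$ is injective on $I_A$, since it is injective on the socle. The quotient $\bar I=I_A/I_A^+$ has no $e$-torsion, so its socle lies in $\bar I^-\subset\mathbb T_\beta(I_A^+)$. By Lemma 2.2, either $\bar I=0$ or $\bar I$ has simple socle $\mathbb T_\beta L_A$.

In the second case $\mathbb T_\beta L_A\cong L_B$ for some $B$ with $H\in S(A,B)$. The extension $D_\beta L_A$ is non-split, so $S(A,B)=\{H\}$ by Proposition 3.3. This proves 1.

If $H$ is a wall, then $D_\beta L_A$ embeds in $I_A$, so $\bar I\ne0$. Hence $\bar I$ embeds in $I_{A^H}$, which defines $x$. Define $y$ symmetrically. By Lemma 2.4,
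$$\ker(yx)=I_A\cap D_\beta(I_A^+)=\ker\theta_H.$$
Two endomorphisms of an indecomposable injective with the same kernel differ by an automorphism on the left. Absorbing this automorphism into $y$ proves 2.

In 3, the image of $I_A^+$ does not contain $L_B$, so it is zero. Now use the injectivity of $I_B$. ∎

Call a finite set $S\subset\mathcal H$ **free at $A$** if the region $A^{S'}$ exists for every $S'\subset S$. It is then free at each of these regions.

**Lemma 4.2.** *Let $S=\{H_1,\dots,H_m\}$ be free at $A$. Then the $\alpha_{H_i}$ are linearly independent. The signs in $\beta_i=\pm\beta_{H_i}$ can be chosen so that the root vectors of the $-\beta_i$ commute.*

*Proof.* Every non-trivial real combination of the $\beta_i$ takes both signs on the regions $A^{S'}$. So it is non-constant, which gives the independence. It also follows that the only non-integral roots in the span of the $\beta_i$ are the $\pm\beta_i$.

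The roots in the span of $\beta_i,\beta_j$ form a finite root system of rank two. Exactly two pairs of its roots are non-integral, and the integral coroots form a closed subsystem. So it is $A_1\times A_1$, or $A_2$, or $B_2$ with $\beta_i,\beta_j$ long. In each case $\beta_i+\beta_j$ is not a root when $(\beta_i,\beta_j)\ge0$. It therefore suffices to make all inner products non-negative.

If $(\beta_i,\beta_j)>0$ with $i\neq j$, then $\beta_i-\beta_j$ is an integral root. Its reflection permutes the $\pm\beta_l$, so by independence it fixes $\beta_l$ for $l\ne i,j$. Thus $(\beta_i,\beta_l)=(\beta_j,\beta_l)$.

Now choose signs with $(\beta_1,\beta_j)\ge0$ for all $j$. The $\beta_j$ not orthogonal to $\beta_1$ then have positive mutual inner products and are orthogonal to the others. Repeat with the others. ∎

For $g\in\mathbb S$, let $g|_S$ be obtained by setting the variables outside $S$ to zero.

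**Lemma 4.3.** *Let $S$ be free at $A$. There are modules $X_n\in\widetilde{\mathcal B}$, for $n\ge1$, with the following properties.*

1. *If $g\in\mathbb S$ kills $\operatorname{Hom}(X_n,I_A)$ for all $n$, then $g|_S=0$.*
2. *On each $X_n$,*
$$h^{\rm nil}=-\sum_H\beta_H(h)\,\theta_H\qquad(h\in\hat{\mathfrak h}).\tag{6}$$

*Proof.* Take $\beta_i$ as in Lemma 4.2, and let $A'$ be the region $A^{S'}$ on which all $\beta_i$ are positive. By (5), the module $X_1=D_{\beta_1}\cdots D_{\beta_m}L_{A'}$ has the composition factors $L_{A^{S'}}$, $S'\subset S$. The action of $\hat{\mathfrak h}$ on it is semisimple. Put
$$X_n=\Psi^{\beta_1}_{z_1}\cdots\Psi^{\beta_m}_{z_m}\Bigl(X_1\otimes\mathbb C[z_1,\dots,z_m]/(z_1^n,\dots,z_m^n)\Bigr).$$
This module is filtered by copies of $X_1$, and $h^{\rm nil}=-\sum_i\beta_i(h)z_i$ on it. For $H\notin S$, all its composition factors lie on one side of $H$, so $\theta_H=0$.

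The localizations and twists commute. So $X_n=\Psi^{\beta_i}_{z_i}D_{\beta_i}X'$, where $\beta_i$ is positive on the regions of all composition factors of $X'$. On $D_{\beta_i}X'$ we have $\theta_{\beta_i}=0$. For the triple of $\beta_i$, the twist fixes $\Omega$ and replaces $h$ by $h-2z_i$, so it replaces $N$ by $N+z_i$. Thus $\theta_{\beta_i}=z_i$ on $X_n$, which proves 2.

If $g|_S\ne0$, then for large $n$ the module $gX_n$ contains $(z_1\cdots z_m)^{n-1}X_n\cong X_1$. So it has a non-zero map to $I_A$, and this map extends to $X_n$. This proves 1. ∎

For $S$ free at $A$, let $J_{A,S}\subset\mathbb S$ be the ideal generated by the $\theta_T$ such that $S\cup T$ is not free at $A$. The ring $\mathbb S/J_{A,S}$ is local and reduced. In it, $\theta_H$ is a non-zero-divisor for each $H\in S$.

**Proposition 4.4.** *Let $S=S(A,B)$. If $S$ is not free at $A$, then $\operatorname{Hom}(I_A,I_B)=0$. Otherwise*
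$$\operatorname{Hom}(I_A,I_B)\cong\mathbb S/J_{A,S},$$
*and a generator is the composite of the maps of Lemma 4.1 along any ordering of $S$. Moreover, (6) holds on every $I_A$.*

*Proof.* First, $\mathbb S$ surjects onto $\operatorname{End}I_A$. The common kernel of the maps $x$ through the walls of $A$ has only $L_A$ as a composition factor. By (F2) it equals $L_A$. An endomorphism killing $L_A$ is therefore a sum of maps factoring through the various $x$. By Lemma 4.1(3), each of these factors through $yx=\theta_H$. So every endomorphism is a scalar plus $\sum_H\theta_H\psi_H$, with $\psi_H\in\operatorname{End}I_A$. Since the $\theta_H$ are locally nilpotent, iteration expresses it as a power series.

Now apply Lemma 4.1(3) repeatedly along an ordering of $S$. If some $A^{S'}$ does not exist, start the ordering with $S'$; this shows that the Hom space is zero. Otherwise the composite $x_S$ generates the Hom space over $\mathbb S$.

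By induction on $|T|$, the endomorphism $\theta_T$ of $I_B$ is zero or factors through $I_{B^T}$. Taking $T$ disjoint from $S$, we see that $J_{A,S}$ kills $x_S$.

Conversely, suppose $gx_S=0$. The endomorphism $\theta_S$ of $I_A$ factors through $x_S$, so $g\theta_S$ kills $I_A$. Lemma 4.3 gives $g|_{S'}=0$ for every $S'\supset S$ that is free at $A$. This says that $g\in J_{A,S}$.

Finally, the difference of the two sides of (6) acts on $I_A$ as some $g\in\mathbb S$. By naturality and Lemma 4.3, $g|_{S'}=0$ for every free $S'$. So $g$ acts as zero. ∎

## 5. Proofs of Theorems B and A

**Proposition 5.1.** *The generators $I_A\rightleftarrows I_{A^H}$ can be chosen so that, writing $x_H$ for all those crossing $H$, we have $x_H^2=\theta_H$ and $x_Hx_{H'}=x_{H'}x_H$.*

*Proof.* For each wall, let $x$ denote the map going from $\beta_H>0$ to $\beta_H<0$, and let $y$ denote the reverse map, with $yx=\theta_H$.

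By Lemma 4.1 applied on the other side, $xy=c\theta_H$ for a unit $c$. From $(xy)^2=\theta_Hxy$ we get $(c-1)\theta_H^2=0$. The endomorphism ring is reduced, so $xy=\theta_H$. We are still free to replace $(x,y)$ by $(cx,c^{-1}y)$ for a unit $c$.

If $\{H_1,H_2\}$ is not free at $A$, both products of $x_{H_1}$ and $x_{H_2}$ vanish on $I_A$. Otherwise we have a *square* of four regions. Let $A$ be its corner on which both $\beta_i=\beta_{H_i}$ are positive, and call the other corners $A^1,A^2,A^{12}$. Write $x_i,y_i$ for the maps crossing $H_i$. By Proposition 4.4,
$$x_2x_1=\omega\,x_1x_2\quad\text{on }I_A$$
for a unit $\omega\in\mathbb S/J_{A,\{H_1,H_2\}}$. We must make $\omega=1$ for all squares at once.

*Step 1: reduction to $\omega=\pm1$.* The functor $M\mapsto\operatorname{Hom}(M^\vee,I_A)^*$ is exact and contravariant, and its value has dimension $[M:L_A]$. So it is represented by $I_A$. Fixing such representations gives $\mathbb S$-linear bijections
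$$\operatorname{Hom}(I_A,I_B)\to\operatorname{Hom}(I_B,I_A),\qquad\phi\mapsto\phi^*,$$
which reverse composition.

Each $x^*$ is a unit multiple of $y$. Units of $\mathbb S$ have square roots, so we can rescale to get $x^*=y$ for every wall. Then $y_1y_2=\omega y_2y_1$. Composing with $x_2x_1=\omega x_1x_2$ gives $\theta_{H_1}\theta_{H_2}=\omega^2\theta_{H_1}\theta_{H_2}$. Hence $\omega^2=1$, and $\omega=\pm1$ because the ring is local. From now on we rescale only by scalars, so each $\omega$ stays a scalar.

*Step 2: a relation in $\operatorname{Ext}^2$.* Use the restriction of $x$ to $D_{\beta_H}L_A\subset I_A$ as the projection in (5). This defines a class $\eta_{A,H}\in\operatorname{Ext}^1_U(L_{A^H},L_A)$. For every square we claim
$$\omega\,\eta_{A,H_1}\eta_{A^1,H_2}+\eta_{A,H_2}\eta_{A^2,H_1}=0.\tag{7}$$

The module $Y=D_{\beta_2}D_{\beta_1}L_A$ has length four and socle $L_A$, so it embeds in $I_A$. Let $Y_1=D_{\beta_1}L_A+D_{\beta_2}L_A$. Then $(x_1,x_2)$ identifies $Y_1/L_A$ with $L_{A^1}\oplus L_{A^2}$, and the extension $Y_1$ has class $(\eta_{A,H_1},\eta_{A,H_2})$.

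We have $x_1Y=D_{\beta_2}L_{A^1}$ and $x_2Y=D_{\beta_1}L_{A^2}$. Identify $Y/Y_1$ with $L_{A^{12}}$ through $x_1x_2$. Then the extension $Y/L_A$ has components $\omega\eta_{A^1,H_2}$ and $\eta_{A^2,H_1}$. The Yoneda product of the two classes of the filtration $L_A\subset Y_1\subset Y$ is zero, and this is (7).

*Step 3: removing the scalars.* Totally order $\mathcal H$. By Proposition 3.3, the space $\operatorname{Ext}_U^{|S(A_0,A)|}(L_A,L_{A_0})$ is one-dimensional; choose a generator $\xi_A$. The same proposition gives $\xi_A\eta_{A,H}\ne0$. Rescale each $x$ so that
$$\xi_A\,\eta_{A,H}=(-1)^{\#\{H'\in S(A_0,A)\,:\,H'<H\}}\;\xi_{A^H}.$$
For every square we then have
$$\xi_A\eta_{A,H_1}\eta_{A^1,H_2}=-\xi_A\eta_{A,H_2}\eta_{A^2,H_1}\ne0.$$
So (7) gives $\omega=1$.

*Step 4: the other corners.* On $I_{A^1}$, the map $x_2y_1-y_1x_2$ vanishes after precomposition with $x_1$. So $\theta_{H_1}$ kills it, and it is zero by Proposition 4.4. The corner $A^2$ is symmetric. On $I_{A^{12}}$, precompose $y_1y_2-y_2y_1$ with $x_1x_2$ and argue in the same way. ∎

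### Proof of Theorem B

For $S$ free at $A$, define the graded ring
$$C_{A,S}=\mathbb C[\theta_H:H\in\mathcal H]\Big/\Bigl(\theta_T\ \ (S\cup T\text{ not free at }A),\quad\sum_H\alpha_H(h)\theta_H\ \ (h\in\mathfrak h)\Bigr).$$

Consider a non-zero monomial with support $T$. By Lemma 4.2, the linear relations express each $\theta_H$ with $H\in S\cup T$ through variables outside $S\cup T$. Applying this to a factor that is repeated, or that lies in $S$, enlarges $S\cup T$. Hence
$$C_{A,S}\text{ is spanned by the }\theta_T\text{ with }T\cap S=\emptyset\text{ and }S\cup T\text{ free at }A.\tag{8}$$
In particular $C_{A,S}$ is finite-dimensional and vanishes above degree $r-|S|$.

Let $I^0_A\subset I_A$ be the common kernel of the $h^{\rm nil}$ for $h\in\mathfrak h$. It is the injective hull of $L_A$ among $\mathfrak h$-semisimple modules. Apply $\operatorname{Hom}(-,I_B)$ to $0\to I_A^0\to I_A\to I_A^{\oplus r}$ and use Proposition 4.4. This gives
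$$\operatorname{Hom}(I^0_A,I^0_B)=\operatorname{Hom}(I_A^0,I_B)\cong C_{A,S}$$
if $S=S(A,B)$ is free at $A$, and zero otherwise. The dimension of this space is $[I_A^0:L_B]$. Only finitely many sets are free at $A$, so $I^0_A$ has finite length.

By Proposition 5.1 and (6), we have a surjection $R\to\bigoplus_{A,B}\operatorname{Hom}(I^0_A,I^0_B)$. In $R$, a word in the $x_H$ starting at $A$ vanishes unless its set of letters is free at $A$, as one sees by reordering it. So $1_BR1_A$ is zero if $S$ is not free, and is otherwise a cyclic $C_{A,S}$-module, with $\theta_H$ acting as $x_H^2$. The surjection is therefore an isomorphism.

The $I^0_A$ are the indecomposable injectives of $\mathcal B$. Hence $M\mapsto\bigoplus_A\operatorname{Hom}(M^\vee,I_A^0)$ is an equivalence from $\mathcal B$ to finite-dimensional $R$-modules. By (8), paths of length greater than $2r$ vanish in $R$. The formula for $L_0$ is (6) with $h=d$. ∎

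### Proof of Theorem A

Finite length is Proposition 3.2. Let $L\in\mathcal C$ be simple, and choose $\Psi$ and $D$ for $L$ as in the proof of that proposition. Fix a simple submodule $L_1\subset\Psi L$. It is highest weight, so by Theorem B it has an injective hull $I$ in $\mathcal C$.

Let $M\in\mathcal C$ have socle $L$, and let $Y\subset\Psi M$ be a non-zero submodule. Then $DY$ is the twist of a non-zero submodule of $M$, so it contains $\Psi L\supset L_1$. Hence $Y$ meets $L_1$, and so contains it. Thus $M^\flat$ has socle $L_1$ and embeds in $I$. By (4),
$$\operatorname{length}M\le\operatorname{length}I.$$

An essential extension of $L$ of maximal length therefore exists, and it is an injective hull. Duality gives projective covers.

Finally, $(L_0^{\rm nil})^{r+1}$ kills $M^\flat$ by Theorem B, so it kills $DM^\flat=\Psi M$. Twisting by scalars does not change $L_0^{\rm nil}$. Every object embeds in a sum of such modules $M$, so the bound on Jordan blocks follows. ∎

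## 6. Theorem C: the negative cases

The finite-dimensional weight modules of a small or unrolled small quantum group form a rigid tensor category. In such a category every projective is injective [EGNO, §6.1]. We show that this fails in the principal block.

Let $k$ be principal and take $\lambda=k\Lambda_0$. Then $\mathcal H$ consists of the hyperplanes $\alpha=n$ with $v\nmid n$. We have $V=L_{A_0}$, where $A_0=\{p:\alpha(p)<1\text{ for all roots }\alpha\}$.

Grade $P_A=R1_A$ by path length. The graded multiplicity of $L_{A^S}$ in $P_A$ is
$$c_{A,S}(q)=q^{|S|}\sum_j\dim(C_{A,S})_j\,q^{2j}.$$

**Lemma 6.1.** *The sets free at $A_0$ are the sets of hyperplanes $\alpha=1$, where $\alpha$ runs over a* clique*: a set of long roots with pairwise inner products $1$.*

*Proof.* Given a clique $\alpha_1,\dots,\alpha_m$, put $p=\frac1{m+1}\sum\alpha_i$. Then $\alpha_i(p)=1$, and $|\gamma(p)|\le\frac m{m+1}$ for all roots $\gamma\ne\pm\alpha_i$. The $\alpha_i$ are independent, so all $2^m$ regions occur near $p$.

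Conversely, short roots lie in the convex hull of the long roots. So every wall of $A_0$ has the form $\alpha=1$ with $\alpha$ long. If two such walls form a free pair, there is a point where $\alpha,\alpha'>1$ and all other roots are less than $1$. So $\alpha+\alpha'$ is not zero, not a root, and not a sum of two other roots.

This excludes $(\alpha,\alpha')<0$. If $(\alpha,\alpha')=0$, irreducibility gives a root $\gamma$ orthogonal to neither. After reflections, $(\gamma,\alpha)=(\gamma,\alpha')=1$. Then $\alpha+\alpha'=\gamma+(-s_\alpha s_{\alpha'}\gamma)$, so this case is excluded too. ∎

**Proposition 6.2.** *If $\mathfrak g$ is not of type $A_1$, $A_2$ or $G_2$, the projective cover of $V$ is not injective.*

*Proof.* Suppose it is injective, with socle $L_B$. Twisting by the finite Weyl group fixes $V$, so it fixes $B$. Since $B$ is convex, it contains $0$, and so $B=A_0$.

Let the socle lie in degree $2\ell$. Up to this shift, $P_{A_0}$ is the graded dual of $1_{A_0}R$. Writing $c_S=c_{A_0,S}$, we get
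$$c_S(q)=q^{2\ell}c_S(q^{-1})\quad\text{for every clique }S.\tag{9}$$
If $S$ lies in a unique maximal clique, the linear relations give $C_{A_0,S}=\mathbb C$. So every such clique has size $\ell$. We now go through the possible systems of long roots.

*Type $A_1^r$, $r\ge2$ ($\mathfrak g=C_r$).* Here $\ell=1$, but $c_\emptyset=1+rq^2$ violates (9).

*Type $A_r$, $r\ge3$ ($\mathfrak g=A_r$ or $B_3$).* The cliques $\{\epsilon_1-\epsilon_j:2\le j\le m\}$ for $m=3$ and $m=4$ each lie in a unique maximal clique, and their sizes differ.

*Type $D_r$, $r\ge5$ ($\mathfrak g=B_r$ or $D_r$).* The cliques $\{\epsilon_1+\epsilon_2,\epsilon_1+\epsilon_3,\epsilon_2+\epsilon_3\}$ and $\{\epsilon_1+\epsilon_j:j\ge2\}$ are maximal, of sizes $3$ and $r-1$.

*Type $D_4$ ($\mathfrak g=B_4$, $D_4$ or $F_4$).* Here $\ell=3$. There are $24$ long roots and $96$ cliques of size two. The coefficient of $q^2$ in $c_\emptyset$ is $20$. The coefficient of $q^4$ is at least $(24+96)-4\cdot24=24$. This violates (9).

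*Types $E_6,E_7,E_8$.* Let $\tilde\alpha$ be the highest root. Let $\gamma_1,\dots,\gamma_m$ be the simple roots along the path from the affine node to the trivalent node. Then
$$S=\{\tilde\alpha-\gamma_1-\dots-\gamma_j:0\le j\le m\}$$
is a clique. A root extending it has the form $\tilde\alpha-\eta$, where $\eta$ is a root with $(\eta,\tilde\alpha)=(\eta,\gamma_1)=1$ and $(\eta,\gamma_j)=0$ for $j\ge2$.

These equations say that each $\gamma_j$ has coefficient $1$ in $\eta$, and that the coefficients of the other two neighbours of $\gamma_m$ add up to $1$. So $\eta$ is $\sum\gamma_j$ plus a non-empty initial segment of one of the two remaining arms. Two such extensions of $S$ are compatible exactly when they use the same arm. One of these arms has length at least two. Adding one or two roots from it gives cliques of different sizes, each lying in a unique maximal clique. ∎

Now let $r=2$. Call a vertex of $\mathcal H$ *simple* if exactly two lines pass through it. The free pairs at a polygon $A$ correspond to its simple vertices.

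**Lemma 6.3.** *If all $m$ vertices of $A$ are simple, then*
$$c_{A,\emptyset}=1+(m-2)q^2+q^4,\qquad c_{A,\{H\}}=q+q^3,\qquad c_{A,\{H,H'\}}=q^2$$
*for its edges $H$ and its vertices $H\cap H'$. If some vertex of $A$ is not simple, $P_A$ vanishes in degree $4$.*

*Proof.* By (8), only $(C_{A,\emptyset})_2$ needs computing; the rest is a count of variables and linear relations. Take the $\alpha_H$ to be inward normals.

Multiply the two linear relations by $\theta_H$. One product eliminates $\theta_H^2$. The other says that $|\det(\alpha_H,\alpha_{H'})|\,\theta_H\theta_{H'}$ is the same for both edges $H'$ adjacent to $H$. The only remaining relations are $\theta_H\theta_{H'}=0$ for pairs that do not meet in a simple vertex. So the dimension is $1$ if all vertices are simple, and $0$ otherwise. ∎

It remains to treat $A_2$ with $v\ge3$, and $G_2$. By Lemma 6.1, $A_0$ is a hexagon with simple vertices. The point $\rho^\vee$ is a non-simple vertex, since the heights of the positive roots are $1,1,2$ for $A_2$ and $1,1,2,3,4,5$ for $G_2$.

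So there are adjacent regions $A,B$ such that all vertices of $A$ are simple and some vertex of $B$ is not. By Lemma 6.3, $L_A$ occurs in the top degree $4$ of $P_A$ and in the top degree $3$ of $P_B$. Both socles therefore contain $L_A$. As $P_A\not\cong P_B$, they cannot both be injective. This proves the negative part of Theorem C.

## 7. Theorem C: $\mathfrak{sl}_3$ with $v=2$

The case $\mathfrak{sl}_2$ is in [ACK]. For $\mathfrak{sl}_3$ and $v=2$ we construct the equivalence explicitly.

### The algebra $R$

Choose roots $\ell_1,\ell_2,\ell_3$ with sum zero. The regions are
$$\{|\ell_j-2s_j|<1,\ j=1,2,3\},\qquad s\in\mathbb Z^3,\quad\sigma:=s_1+s_2+s_3\in\{0,\pm1\}.$$
They are hexagons for $\sigma=0$ and triangles otherwise. All vertices are simple.

Take $\alpha_H=\ell_j$ for the lines $\ell_j=\text{const}$. Let $a_j$ be the sum of the arrows raising $s_j$, and $b_j$ the sum of those lowering $s_j$, each multiplied by $(-1)^{s_1+\dots+s_{j-1}}$. The relations (1) become
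$$\{a_i,a_j\}=\{b_i,b_j\}=0,\qquad\{a_i,b_j\}=\delta_{ij}\Theta,$$
with $\Theta$ independent of $i$.

Decompose an $R$-module as $M=M_{-1}\oplus M_0\oplus M_1$ according to $\sigma$. Let $\pi_\pm$ be the projection onto $M_{\pm1}$. We use three rules. The first two follow from anticommutation and the range of $\sigma$, and the third from Theorem B.

- $a_ib_j=0$ on $M_{\pm1}$ for $i\ne j$.
- $a_ia_j=b_ib_j=0$ on $M_0$.
- Products of five generators vanish.

### The quantum group

We use the definition in [CRR, §2]. The parameters $\pm\sqrt{-1}$ give the same abelian category. A module with weights in the root lattice $Q$ is a $Q$-graded space with operators $E_j,F_j$ of degrees $\pm\alpha_j$ such that, on weight $\mu$,
$$E_j^2=F_j^2=0,\qquad[E_i,F_j]=\delta_{ij}\sin\tfrac{\pi(\mu,\alpha_j)}2,$$
$$(E_1E_2)^2=(E_2E_1)^2,\qquad(F_1F_2)^2=(F_2F_1)^2.$$
On weight $m\alpha_1+n\alpha_2$, write $F_1=(-1)^{m+1+\lfloor n/2\rfloor}f_1$ and $F_2=(-1)^{n+1+\lfloor m/2\rfloor}f_2$. The square and quartic relations keep their form. With $\bar m,\bar n\in\{0,1\}$ the parities of $m,n$, the commutation relations become
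$$\{E_1,f_1\}=\bar n,\quad\{E_2,f_2\}=\bar m,\quad E_2f_1=(-1)^nf_1E_2,\quad E_1f_2=(-1)^mf_2E_1.$$

### The functor

Put $\Phi M=\bigoplus_{i,j\in\{0,1\}}\Phi_{ij}$, where $\Phi_{00}=M_0$ and the other three summands are copies of $M_{-1}\oplus M_1$. Give a vector of degree $s$ in $\Phi_{ij}$ the weight
$$(-2s_1+i\sigma)\alpha_1+(2s_2-j\sigma)\alpha_2.$$
The operators $E_1,f_1$ change $i$, and $E_2,f_2$ change $j$. With $G=1+a_2a_1+b_1b_2$, define them by the following table.

| on | $E_1$ | $f_1$ | $E_2$ | $f_2$ |
|---|---|---|---|---|
| $\Phi_{00}$ | $b_1+a_3$ | $a_1-b_3$ | $a_2-b_3$ | $b_2+a_3$ |
| $\Phi_{10}$ | $b_1+a_3$ | $a_1-b_3$ | $G\pi_-$ | $G\pi_+$ |
| $\Phi_{01}$ | $\pi_+$ | $\pi_-$ | $b_3-a_2$ | $-b_2-a_3$ |
| $\Phi_{11}$ | $\pi_-$ | $\pi_+$ | $\pi_+G^{-1}$ | $\pi_-G^{-1}$ |

The weights, squares and anticommutators are immediate. For the remaining relations, use the three rules and
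$$G^{-1}=1-a_2a_1-b_1b_2+(a_2a_1+b_1b_2)^2.$$
Both sides of each relation then take the value shown below.

| on | $E_2f_1$ | $E_1f_2$ | $(E_1E_2)^2$ | $(f_1f_2)^2$ |
|---|---|---|---|---|
| $\Phi_{00}$ | $-b_3$ | $a_3$ | $b_1a_2$ | $a_1b_2$ |
| $\Phi_{10}$ | $a_2a_1$ | $b_1b_2$ | $a_2a_3$ | $b_3b_2$ |
| $\Phi_{01}$ | $a_1a_2$ | $b_2b_1$ | $b_1b_3$ | $a_3a_1$ |
| $\Phi_{11}$ | $b_3$ | $a_3$ | $0$ | $0$ |

So $\Phi$ is an exact, faithful functor to quantum group modules.

It is also full. Let $(\phi_{ij})$ be a homomorphism $\Phi M\to\Phi M'$. Compatibility with $E_1,f_1$ shows that $\phi_{01}=\phi_{11}$ and that this map commutes with $\pi_\pm$. Compatibility with $E_2,f_2$ shows that $\phi_{10}$ commutes with $\pi_\pm$ and that $G\phi_{10}=\phi_{11}G$. Since $\pi_\pm G\pi_\pm=\pi_\pm$, we get $\phi_{10}=\phi_{11}$. The remaining entries of the first table show that the resulting graded map $M\to M'$ commutes with all $a_j$ and $b_j$.

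### The image

Identify $m\alpha_1+n\alpha_2$ with the point $(\ell_1,\ell_2)=(-m,n)$. For a hexagon $A$, the module $\Phi L_A$ is one-dimensional, with weight the centre of $A$. For a triangle it is simple of dimension three, with weights the vertices of $A$. The module $\Phi L_{A_0}$ is trivial.

We use the following facts from [CRR, §2]. The Verma module of highest weight $\nu+\rho$, for $\nu\in Q$, has character $e^\nu(2+\sum_\alpha e^\alpha)$, where $\alpha$ runs over the six roots. It is simple if $\nu\in2Q$. BGG reciprocity holds, and there is a duality fixing the simple modules.

If $\nu\notin2Q$, then $\nu$ is a vertex of $\mathcal H$. The Verma character is then the sum of the characters of $\Phi L_A$ over the four regions at $\nu$. By reciprocity, the projective cover of $\Phi L_A$ has dimension $8\cdot6=48$ for a hexagon and $8\cdot3=24$ for a triangle.

On the other hand, Lemma 6.3 gives
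$$\dim\Phi P_A=6+12\cdot3+6=48\quad\text{for a hexagon},$$
$$\dim\Phi P_A=3\cdot3+6+3\cdot3=24\quad\text{for a triangle}.$$
Since $\Phi$ is fully faithful, $\Phi P_A$ has simple top $\Phi L_A$. By dimension, it is the projective cover.

It follows that $\Phi$ is an equivalence onto the category of modules whose composition factors are among the $\Phi L_A$. This category is connected, is closed under projective covers and duality, and contains the trivial module. It is therefore the principal block. This completes the proof of Theorem C. ∎
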